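# The approximation threshold of stable matching with one-sided ties is 1 + 1/e

Claude

*Autonomous unpublished manuscript*

**Abstract.** For maximum stable matching with ties on one side, the best known approximation ratio is $1+1/e$, and the best known Unique Games lower bound is $5/4$. We close this gap by showing that $1+1/e$ is optimal. More precisely, for ties of length at most $L$, the Unique Games threshold is $1+(1-1/L)^L$ for one-sided ties and $(3L-2)/(2L-1)$ for two-sided ties.

We also give an edge-duplication algorithm with ratio $1+1/e+\varepsilon$ that runs in time $O(|E|/\varepsilon)$. It extends, in polynomial time, to arbitrary matroid constraints on the side with ties, where the best previous ratio was $3/2$.

## 1. Introduction

An instance of Max-SMTI is a bipartite graph of men and women, with edge set $E$. Each agent ranks its neighbours, possibly with ties, and prefers any neighbour to being unmatched. An edge *blocks* a matching if both endpoints strictly prefer it to their current situation. A matching with no blocking edge is *stable*. The goal is to find a stable matching of maximum size, denoted OPT. Ties are *one-sided* if all men have strict preferences.

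### Previous results

| Ties | Best algorithm | Previous Unique Games hardness | Hardness proved here |
|---|---|---|---|
| One-sided | $1+1/e$ [15] | $5/4$ [8] | $1+1/e$ |
| One-sided, length $\le L$ | $1+(1-1/L)^L$ [16] | $5/4$ [8] | $1+(1-1/L)^L$ |
| Two-sided, length $\le L$ | $\frac{3L-2}{2L-1}$ [14] | $4/3$ [21] | $\frac{3L-2}{2L-1}$ |
| Two-sided | $3/2$ [13, 17, 19] | $4/3$ [21] | $3/2$ |

Each hardness entry excludes every smaller constant. The earlier bounds in the table match only for $L=2$.

For unbounded two-sided ties, Dudycz, Manurangsi and Marcinkowski [6] proved hardness $3/2$ under stronger assumptions: the Small Set Expansion Hypothesis, or a version of the Unique Games Conjecture with expansion. The numbers in the last column were known as lower bounds on the integrality gap of the natural linear program, by Iwama, Miyazaki and Yanagisawa [11].

The $1+1/e$ algorithm of Lam and Plaxton [15] solves that linear program. For unbounded one-sided ties, the best ratio I know of without it is $13/9$, by Huang and Kavitha's algorithm [10] as analysed in [1]. With matroid constraints, the best ratio I know of is $3/2$ [2, 3, 22].

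### New results

A *unique game* is an unweighted bipartite graph with a permutation $\pi_{ab}$ of $[R]$ on each edge $ab$. A labelling of the vertices satisfies $ab$ if $\pi_{ab}$ maps the label of $a$ to the label of $b$. The *value* of the game is the largest fraction of edges that one labelling satisfies.

A task is *UG-hard* if there are $\eta,s>0$ such that, for every fixed $R$, distinguishing value at least $1-\eta$ from value at most $s$ reduces to it in polynomial time.

**Theorem 1.** For all $L\ge2$ and $\varepsilon>0$, it is UG-hard to approximate Max-SMTI

* (a) within $1+(1-1/L)^L-\varepsilon$, when ties are one-sided and have length at most $L$;
* (b) within $\frac{3L-2}{2L-1}-\varepsilon$, when ties have length at most $L$.

Taking $L$ large, the ratios $1+1/e-\varepsilon$ for one-sided ties and $3/2-\varepsilon$ for general ties are UG-hard.

Khot's Unique Games Conjecture turns UG-hardness into NP-hardness. A proof of the conjecture, in the unweighted bipartite form used here, was announced in [18, Theorem 1.1]. Given that theorem, all four ratios in the table are optimal unless P = NP. The proofs below do not depend on [18].

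**Theorem 2.** For every integer $k\ge1$, Max-SMTI with one-sided ties can be approximated within
$$1+\Big(\frac{k}{k+1}\Big)^k\ \le\ 1+\frac1e+\frac1{ek}$$
by one run of deferred acceptance on $2k$ copies of each edge, followed by rounding. If $k$ is a power of two, the running time is $O(k|E|)$. The same ratio is attained in time polynomial in $k$ and $|E|$ for many-to-one matching with an arbitrary matroid constraint on the side with ties.

### Method and credit

The algorithm uses the edge-duplication technique of Csáji [2], which builds on Yokoi [22] and on Csáji, Király and Yokoi [3]. Each edge is replaced by parallel copies, and the copies are ranked so that ordinary stability forces additional structure.

In the algorithm, the copies carry a scale of priorities. This scale yields a recurrence with solution $(1+1/k)^k$. The use of several proposals per man comes from [10, 14], and promotion after rejection comes from Király [13].

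In the reduction, the edges form ranked layers, and later layers reach farther in the unique game. By pigeonhole, a stable matching hardly uses some layer, but that layer can still block. This replaces the expansion assumption of [6]. It also allows all ties to be confined to a fixed gadget. Last-choice private partners are a standard device, as in reductions from minimum maximal matching [6, 9]. Decoding to short lists of labels follows [5, 12].

## 2. The algorithm

### 2.1 Model

Each edge belongs to one man $u\in U$, who orders his edges strictly by $\succ_u$. The other side is described by a matroid on $E$ with rank function $r$, given by an oracle, and by values $\nu:E\to\mathbb R$. Larger values are preferred, and equal values are ties.

A *matching* is an independent set with at most one edge per man. A matching $M$ is *stable* if, for each edge $f$ of each man $u$,
$$M(u)\succeq_u f\qquad\text{or}\qquad f\in\operatorname{span}\{g\in M:\nu(g)\ge\nu(f)\}.\tag{1}$$
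Ordinary Max-SMTI with one-sided ties is the case where $r(F)$ counts the women incident to $F$.

We treat copies of an edge as parallel elements, so $r$, span and $\nu$ extend to copies. A set $Y$ of copies is *$k$-independent* if $|Y'|\le k\,r(Y')$ for every $Y'\subseteq Y$.

We use three classical facts.

* The $k$-independent sets form a matroid, the $k$-fold union, whose independence can be tested in polynomial time [20].
* A point in the independence polytopes of two matroids is a convex combination of common independent sets. Such a combination can be found in polynomial time [20].
* Given two matroids on one ground set, each with a linear order, a *kernel* exists and can be found in polynomial time (Fleiner [7]). A kernel is a common independent set $X$ such that every $c\notin X$ is spanned, in one of the matroids, by the elements of $X$ that are better than $c$ in that matroid's order.

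### 2.2 The duplicated instance

Replace each man $u$ by $k$ *tokens* $(u,1),\dots,(u,k)$, each of capacity one. For each edge $f$ of $u$, give token $(u,j)$ two copies of $f$:

* an *ordinary* copy $f_j$, of priority $j$;
* a *promoted* copy $f_j^*$, of priority $0$.

A token prefers all its ordinary copies to all its promoted copies. Within each kind it follows $\succ_u$.

The other side accepts $k$-independent sets. It ranks copies by larger value first, then by smaller priority number, then arbitrarily.

Compute a kernel $X$ of this instance. In the ordinary case, this is the Gale–Shapley algorithm with capacity $k$ for every woman.

Call $Z\subseteq X$ *full* if $|Z|=k\,r(Z)$. A union of full sets is full, since $X$ is $k$-independent and
$$k\,r(Z\cup Z')\le k\,r(Z)+k\,r(Z')-k\,r(Z\cap Z')\le|Z\cup Z'|.$$

**Lemma 3.** Suppose a token strictly prefers one of its copies $c$ to its situation in $X$. Then $c\in\operatorname{span}Z$ for some full set $Z$ whose elements are all ranked above $c$ by the other side.

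*Proof.* By the kernel property, there is a circuit $Z+c$ of the $k$-fold union in which $Z\subseteq X$ consists of copies better than $c$. Then
$$|Z|+1>k\,r(Z+c)\ge k\,r(Z)\ge|Z|.$$
By integrality, the last two inequalities are equalities. ∎

### 2.3 Rounding

We output a matching $M$ with the following properties.

* **(R1)** $|M|\ge|X|/k$.
* **(R2)** Every edge of $M$ has a copy in $X$. Every man whose tokens are all matched in $X$ is matched in $M$.
* **(R3)** Every full set $Z$ is spanned by the edges of $M$ that have a copy in $Z$.

To find $M$, let $x_f$ be the number of copies of $f$ in $X$, divided by $k$. The vector $x$ lies in the independence polytopes of both sides. Write it as a convex combination of matchings with positive coefficients, and let $M$ be the largest of them.

Then $M$ lies in the support of $x$, and every polytope inequality that is tight for $x$ is tight for $M$. This gives (R1) and (R2). If $Z$ is full and $F$ is its set of underlying edges, then $x(F)\ge|Z|/k=r(F)$. Hence $|M\cap F|=r(F)$, which gives (R3).

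In the ordinary case there is a faster method when $k$ is a power of two. View $X$ as a bipartite multigraph on the original agents, of maximum degree at most $k$. Colouring edges alternately along an Euler partition splits it into two parts whose degrees differ by at most one at every vertex. Keep the larger part and repeat, for $\log_2k$ rounds in all.

The result is a matching of size at least $|X|/k$ that covers every vertex of degree $k$. Here a full set consists of all $k$ copies held by each of some set of women, so (R1)–(R3) hold. Building the lists, running Gale–Shapley and rounding take $O(k|E|)$ time in total.

**Lemma 4.** $M$ is stable.

*Proof.* Let $f$ be an edge of $u$, and suppose $u$ is unmatched or prefers $f$ to $M(u)$. By (R2), some token $(u,j)$ is unmatched or holds a copy of an edge worse than $f$. This token prefers $f_j$ to its situation. By Lemma 3, $f$ is spanned by a full set whose values are all at least $\nu(f)$. Now (R3) gives the second alternative in (1). ∎

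### 2.4 The ratio

For $0\le i\le k$, call a copy *$(a,i)$-high* if its value exceeds $a$, or if its value is $a$ and its priority is at most $i$. Call an edge $f$ *$i$-closed* if it is spanned by a full set of $(\nu(f),i)$-high copies.

Let $N$ be any stable matching. Let $N_i$ consist of the edges of $N$ that are not $i$-closed, and put $n_i=|N_i|$.

Let $f\in N_0$ be an edge of $u$. If a token $(u,j)$ were unmatched, Lemma 3 applied to $f_j^*$ would make $f$ $0$-closed. So all tokens of $u$ are matched, and
$$n_0\le|X|/k.\tag{2}$$

Next let $j\ge1$, and let $f\in N_j$ be an edge of $u$. By Lemma 3, token $(u,j)$ holds a copy that it likes at least as much as $f_j$. This must be an ordinary copy $g_j$ with $g\succeq_u f$. Moreover,
$$g\in\operatorname{span}\{g'\in N:\nu(g')\ge\nu(g)\}.\tag{3}$$
This is trivial if $g=f$, and otherwise follows from the stability of $N$.

Let $T_i\subseteq X$ be the set of these held copies, over all $j>i$ and $f\in N_j$. They belong to distinct tokens, so $|T_i|=\sum_{j>i}n_j$.

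**Lemma 5.** For $0\le i\le k$, we have $|T_i|+k(|N|-n_i)\le|X|$.

*Proof in the ordinary case.* Let $f\in N\setminus N_i$. The woman of $f$ holds $k$ copies, all $(\nu(f),i)$-high. By (3), a copy in $T_i$ at this woman would have value at most $\nu(f)$ and priority greater than $i$. So none of her copies lies in $T_i$. Distinct edges of $N$ have distinct women, and the inequality follows.

*Proof for a general matroid.* Let $Y$ consist of $k$ new copies of each edge in $N\setminus N_i$. We first show that $T_i\cup Y$ is $k$-independent. Otherwise it contains a circuit $C$ of the $k$-fold union. Let $a$ be the least value in $C$.

*Case 1: some $c\in C\cap T_i$ has value $a$.* Let $Z_a$ be the union of all full sets of $(a,i)$-high copies. It is full. It does not contain $c$, whose priority exceeds $i$.

Each element of $C\cap Y$ is a copy of an $i$-closed edge of value at least $a$, so it is spanned by $Z_a$. Since $Z_a$ is full, that element is also spanned by $Z_a$ in the $k$-fold union. Hence, in the $k$-fold union, $X-c$ spans $C-c$ and therefore spans $c$. This contradicts the $k$-independence of $X$.

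*Case 2: every element of $C\cap T_i$ has value greater than $a$.* Then $C$ contains a new copy of some $f\in N$ with $\nu(f)=a$. Remove all new copies of $f$ from $C$, obtaining $C'$.

By (3), $C'$ is spanned by $N-f$. Since $N$ is independent, $r(C')=r(C)-1$. Thus $|C'|\ge|C|-k>k\,r(C')$, contradicting the minimality of $C$.

So $T_i\cup Y$ is $k$-independent. Let $Z$ be the union of all full sets. It spans $Y$, so
$$|T_i\cap Z|+|Y|\le k\,r(Z)=|Z|.$$
Adding $|T_i\setminus Z|\le|X\setminus Z|$ proves the lemma. ∎

*Proof of Theorem 2.* Put $D=|N|-|X|/k$. Lemma 5 says that
$$n_i\ge D+\frac1k\sum_{j>i}n_j\qquad(0\le i\le k).$$
Downward induction gives $n_i\ge D(1+1/k)^{k-i}$. By (2), $D\le(1+1/k)^{-k}|X|/k$. With (R1),
$$|N|=\frac{|X|}k+D\le\Big(1+\Big(\frac k{k+1}\Big)^k\Big)|M|.$$
The remaining inequality in the theorem follows from $(1+1/k)^{k+1}\ge e$. ∎

## 3. Gadgets for the lower bound

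A *gadget* is a Max-SMTI instance $H$ with men $P$ and women $Q$, where $|P|=|Q|=h$, together with a finite family $(\mu_\omega)_{\omega\in\Omega}$ of stable matchings. For an agent $z$, put
$$S_z=\{\omega\in\Omega: z\text{ is unmatched in }\mu_\omega\}.$$
We require
$$|S_p|+|S_q|<|\Omega|\qquad\text{for all }p\in P,\ q\in Q.\tag{4}$$
The *deficiency* $\alpha$ of the gadget is the average of $1-|\mu_\omega|/h$ over $\omega\in\Omega$.

**Theorem 6.** Fix a gadget of deficiency $\alpha$, and fix $0<\varepsilon<\alpha/2$. Given a Max-SMTI instance and an integer $n$, it is UG-hard to distinguish
$$\mathrm{OPT}\ge(1+\alpha-\varepsilon)n\qquad\text{from}\qquad\mathrm{OPT}<(1+\varepsilon)n.$$
This holds even when every tie in the instance is a copy of a tie in the gadget, on the same side.

We prove this in Sections 4 and 5. Theorem 1 follows from two gadgets.

**One-sided ties.** The men are the points of $[L]^L$, and the women are the axis-parallel lines. There are $L^L$ of each. A man ranks the $L$ lines through him strictly, in the order of their directions $1,\dots,L$. A woman ties her $L$ points.

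Let $\Omega=[L]^L$. In $\mu_\omega$, a man $p$ takes his line in the first direction $i$ for which $p_i=\omega_i$. He is unmatched if there is no such $i$. A line in direction $i$ has exactly one point with $i$th coordinate $\omega_i$, so $\mu_\omega$ is a matching. That line is matched exactly when its $j$th coordinate differs from $\omega_j$ for every $j<i$.

If $p$ prefers his line in direction $i$ to his situation, then $p_j\ne\omega_j$ for all $j\le i$. That line is therefore matched, and it is indifferent among its points. So $\mu_\omega$ is stable.

For uniform $\omega$, each man is unmatched with probability $\alpha=(1-1/L)^L$. A line in direction $i$ is unmatched with probability $1-(1-1/L)^{i-1}<1-\alpha$. Thus (4) holds, and Theorem 6 gives Theorem 1(a).

**Two-sided ties.** Let $\Omega=[2L-1]$. The men are the $(L-1)$-subsets of $\Omega$, the women are the $L$-subsets, and adjacency is containment. Every agent has $L$ neighbours and ties them all.

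The matching $\mu_\omega$ matches $p$ to $p\cup\{\omega\}$ whenever $\omega\notin p$. Unmatched men contain $\omega$ and unmatched women do not, so they are never adjacent. Hence $\mu_\omega$ is stable.

Every agent has $|S_z|=L-1$. Thus (4) holds with $\alpha=\frac{L-1}{2L-1}$, and Theorem 6 gives Theorem 1(b).

## 4. Two tools

### 4.1 Dense subsets of a product space

We use the following consequence of Dinur, Mossel and Regev [5, Theorem 3.1].

> Let $W$ be a symmetric Markov operator on a finite set $\Omega$, all of whose eigenvalues except one have absolute value less than $1$. For every $\delta>0$ there are $\tau>0$ and $\kappa\in\mathbb N$ with the following property, for every $R$. If $f,g:\Omega^R\to[0,1]$ have means at least $\delta$, and $\min(I_r^{\le\kappa}(f),I_r^{\le\kappa}(g))<\tau$ for all $r\in[R]$, then $\langle f,W^{\otimes R}g\rangle>0$.

Here $I_r^{\le\kappa}$ is the degree-$\kappa$ influence of coordinate $r$ under the uniform measure. These influences sum to at most $\kappa$ and are nondecreasing in $\kappa$. They are unchanged by permuting the symbols of $\Omega$, and they are permuted along with the coordinates.

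**Lemma 7.** For every finite $\Omega$ and $\delta>0$ there is an integer $t$ such that, for every $R$, each $A\subseteq\Omega^R$ can be assigned a set $J(A)\subseteq[R]$ of size at most $t$ with the following property. Suppose that

* $S,T\subseteq\Omega$ satisfy $|S|+|T|<|\Omega|$;
* $A,B\subseteq\Omega^R$ have density at least $\delta$;
* $\pi$ is a permutation of $[R]$ with $\pi(J(A))\cap J(B)=\emptyset$.

Then there are $x\in A$ and $y\in B$ such that $(x_r,y_{\pi(r)})\notin S\times T$ for all $r$.

*Proof.* First fix $S$ and $T$. By permuting the symbols in $B$ and $T$, we may assume that $S\cap T=\emptyset$.

Join two distinct symbols unless one lies in $S$ and the other in $T$. Some symbol lies outside $S\cup T$, so this graph is connected. Let $W$ move along each edge with probability $1/|\Omega|$, and otherwise stay put. Then $W$ is symmetric and irreducible with positive diagonal, so the quoted result applies to it. Also $W$ vanishes on $S\times T$.

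Take the least $\tau$ and the greatest $\kappa$ over the finitely many pairs $(S,T)$. Define
$$J(A)=\{r:I_r^{\le\kappa}(1_A)\ge\tau\},\qquad t=\lceil\kappa/\tau\rceil.$$
By permuting the coordinates of $B$, we may assume that $\pi$ is the identity. Then $\langle1_A,W^{\otimes R}1_B\rangle>0$. So some $x\in A$ and $y\in B$ have $W(x_r,y_r)>0$ for all $r$. ∎

### 4.2 Unique games of bounded degree

We consider multigraphs, with loops allowed, in which each oriented edge carries a permutation of $[R]$. Reversing an edge inverts its permutation. The permutation of a walk is the composition of the permutations along it.

In the next lemma, the degree does not depend on $\eta$ or $R$. The proof uses the familiar method of expander replacement (see [4]).

**Lemma 8.** For all $\delta\in(0,1)$ and $m\in\mathbb N$ there are $d\in\mathbb N$, $s>0$, and a polynomial-time map from unique games $\mathcal G$ to such multigraphs $\Gamma$, with the following properties. Write $V$ for the vertex set of $\Gamma$.

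* (a) Every vertex has at most $2d$ neighbours.
* (b) If $\mathcal G$ has value at least $1-\eta$, there are $\sigma:V\to[R]$ and $V_0\subseteq V$, with $|V_0|\le\eta|V|$, such that $\sigma$ satisfies every edge with both ends outside $V_0$.
* (c) Suppose $\mathcal G$ has value at most $s$. Let $V'\subseteq V$ have size at least $\delta|V|$, and give each $u\in V'$ a list $\Lambda_u\subseteq[R]$ of size at most $m$. Then there is a walk of length $3$ from some $u\in V'$ to some $u'\in V'$ whose permutation $\pi$ satisfies $\pi(\Lambda_u)\cap\Lambda_{u'}=\emptyset$.

*Proof.* Put $\lambda=\delta^2/(6(m+1))$ and $s=\delta^2/(4m^2)$. For some $d=d(\lambda)$, one can construct in polynomial time, on any number of vertices, a $d$-regular multigraph whose walk operator is within $\lambda$ of the averaging operator in operator norm. For example, take a constant power of a standard expander with loops added [4].

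Let $V$ be the set of edges of $\mathcal G$, and let $\pi_v$ be the permutation of $v\in V$. Build $\Gamma$ as follows.

* On each class of edges sharing a left endpoint, place such an expander. Its edges carry the identity.
* On each class of edges sharing a right endpoint, place such an expander. Its edges $v\to v'$ carry $\pi_{v'}^{-1}\pi_v$.

This gives (a). For (b), take an optimal labelling of $\mathcal G$. Let $\sigma(v)$ be the label of the left endpoint of $v$, and let $V_0$ be the set of unsatisfied edges of $\mathcal G$.

For (c), let $W_1,W_2$ be the walk operators of the left and right expanders. Let $\Pi_1,\Pi_2$ be the orthogonal projections that average over left and right classes. Then $\|W_i-\Pi_i\|\le\lambda$, and all four operators are contractions.

These operators also act coordinatewise on functions $f:V\to\mathbb R^R$, with inner product $\mathbb E_v\langle f(v),g(v)\rangle$. Define an isometry $O$ of this space by $(Of)(v)_{\pi_v(r)}=f(v)_r$.

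Suppose the conclusion of (c) fails. Put $\Lambda_v=\emptyset$ for $v\notin V'$, and let $f(v)$ be the indicator vector of $\Lambda_v$. Then $\|f\|^2\le m$.

Take a random walk $v_0v_1v_2v_3$ from a uniform vertex, making a left step, a right step and a left step. Let $\pi$ be its permutation. Then
$$\begin{aligned}
\langle OW_1f,\,W_2OW_1f\rangle
&=\mathbb E\,|\pi(\Lambda_{v_0})\cap\Lambda_{v_3}|\\
&\ge\Pr[v_0,v_3\in V']\\
&=\langle W_11_{V'},\,W_2W_11_{V'}\rangle\\
&\ge\|\Pi_2\Pi_11_{V'}\|^2-3\lambda\ \ge\ \delta^2-3\lambda.
\end{aligned}$$
Replacing the three walk operators on the left by projections changes that expression by at most $3\lambda m$. Hence
$$\langle O\Pi_1f,\,\Pi_2O\Pi_1f\rangle\ge\delta^2/2.\tag{5}$$

For $v=ab$, the vector $g_a=(\Pi_1f)(v)$ depends only on $a$, and the vector $g_b=(\Pi_2O\Pi_1f)(v)$ depends only on $b$. Both are nonnegative, with coordinate sum at most $m$.

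Label the vertices $z$ of $\mathcal G$ independently, choosing label $r$ with probability at least $g_z(r)/m$. By (5), the expected fraction of satisfied edges is at least $\delta^2/(2m^2)>s$. This is a contradiction. ∎

## 5. Proof of Theorem 6

### 5.1 Construction

Choose the constants in the following order.

1. Put $K=\lceil4/\varepsilon\rceil$ and $\delta=\varepsilon/8$.
2. Put $\ell_0=0$ and $\ell_j=K\ell_{j-1}+3$ for $1\le j\le K$.
3. Take $t$ from Lemma 7, and then $d$ and $s$ from Lemma 8 with $m=2t$.
4. Put $\eta=\varepsilon/\big(2(2d+1)^{\ell_K}\big)$.

Given a unique game $\mathcal G$ over $[R]$, construct $\Gamma$ by Lemma 8.

For each $(v,x)\in V\times\Omega^R$, create a copy of the gadget, with men $(v,x,p)$ and women $(v,x,q)$. These are the *core agents*. There are $n=h|V||\Omega|^R$ of them on each side. Give every core agent a new *private partner*, who has no other neighbour.

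Call a pair $(u,x,p),(v,y,q)$ *$\ell$-admissible* if $\Gamma$ has a walk of length at most $\ell$ from $u$ to $v$ whose permutation $\pi$ satisfies
$$(x_r,y_{\pi(r)})\notin S_p\times S_q\qquad\text{for all }r\in[R].\tag{6}$$

The edges come in layers.

* Layer $0$ consists of the edges of the gadget copies.
* For $1\le j\le K$, layer $j$ contains a copy of every $\ell_j$-admissible pair.
* Layer $K+1$ joins each core agent to its private partner.

Every agent strictly prefers earlier layers to later ones. Within layer $0$, preferences are those of the gadget. Within every other layer, they are strict and arbitrary.

Both endpoints agree on the order of parallel copies. We keep only the best copy of each pair, so the final graph is simple. The only ties are gadget ties. For fixed $R$, the construction takes polynomial time.

### 5.2 Completeness

We need a standard monotonicity property.

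**Lemma 9.** If $M'$ is stable in the instance induced by some subset of the agents, then the whole instance has a stable matching of size at least $|M'|$.

*Proof.* Break all ties, putting each agent's $M'$-partner first within its tie. Then $M'$ remains stable in the induced instance. Let $M$ be a stable matching of the whole strict instance. It is also stable for the original preferences.

Suppose $|M|<|M'|$. Then $M\triangle M'$ contains an alternating path $z_0z_1\dots z_{2b+1}$ that starts and ends with $M'$-edges and whose endpoints are unmatched in $M$. All its vertices are matched in $M'$, so they lie in the induced instance.

The vertex $z_0$ prefers $M'$. If $z_{2i}$ prefers $M'$, then $z_{2i+1}$ prefers $M$, since $M$ is stable. If also $i<b$, then $z_{2i+2}$ prefers $M'$, since $M'$ is stable. Thus $z_{2b+1}$ prefers $M$, although it is unmatched in $M$. This is a contradiction. ∎

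Suppose $\mathcal G$ has value at least $1-\eta$, and take $\sigma$ and $V_0$ from Lemma 8(b). Call $v\in V$ *good* if its distance from $V_0$ exceeds $\ell_K$. At most $\eta(2d+1)^{\ell_K}|V|=\varepsilon|V|/2$ vertices are not good.

Consider the instance induced by the core agents at good vertices and their private partners. In the gadget copy $(v,x)$, use the matching $\mu_{x_{\sigma(v)}}$. Match every remaining core agent to its private partner.

This matching is stable in the induced instance:

* No edge of layer $0$ blocks, since each $\mu_\omega$ is stable.
* No edge of layer $K+1$ blocks, since every core agent is matched.
* An edge between $(u,x,p)$ and $(v,y,q)$ in another layer can block only if both agents are with their private partners. This means $x_{\sigma(u)}\in S_p$ and $y_{\sigma(v)}\in S_q$. Since $u$ is good, the walk witnessing admissibility avoids $V_0$, so $\pi(\sigma(u))=\sigma(v)$. This contradicts (6).

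A gadget copy using $\mu_\omega$ contributes $|\mu_\omega|+2(h-|\mu_\omega|)$ edges. The average over $x$ is $(1+\alpha)h$. By Lemma 9,
$$\mathrm{OPT}\ge(1+\alpha)(1-\varepsilon/2)\,n\ge(1+\alpha-\varepsilon)\,n.$$

### 5.3 Soundness

Suppose $\mathcal G$ has value at most $s$. Assume for contradiction that $M$ is a stable matching with $|M|\ge(1+\varepsilon)n$.

Every core agent is matched, since otherwise it would block with its private partner. So $|M|$ equals $n$ plus the number of core women with private partners. Equally many core men have private partners. Both numbers are therefore at least $\varepsilon n$.

**Step 1: a rarely used layer.** At most $n$ edges of $M$ join two core agents. Choose $j\in\{1,\dots,K\}$ such that at most $n/K$ edges of $M$ lie in layer $j$.

Let $A$ and $B$ be the sets of core men and core women matched in layers later than $j$. Then $|A|\ge\varepsilon n$. Moreover,
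$$\text{no pair in }A\times B\text{ is }\ell_j\text{-admissible}.\tag{7}$$
Indeed, such a pair would be joined in a layer at most $j$, and would block $M$.

**Step 2: many men of $A$ are close to women of $B$.** Fix any bijection $\varphi:P\to Q$. Call $(v,x,\varphi(p))$ the *twin* of $(v,x,p)$. Twins need not be adjacent.

From each man of $A$, trace a path as follows. Move to his twin. If she is matched in layer $j$ or later, stop. Otherwise move to her partner in $M$ and repeat.

These paths are components of the union of two matchings: the twin pairing, and the part of $M$ in layers before $j$. Each starts at a man not covered by the latter matching and ends at a woman. So the paths are vertex-disjoint.

At most $n/K$ paths end at a woman matched in layer $j$. At most $n/K$ paths contain more than $K$ men. Discard both kinds. At least $\varepsilon n-2n/K\ge\varepsilon n/2$ paths remain, and all of them end in $B$.

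A twin step does not change the vertex of $\Gamma$. An edge in a layer before $j$ moves it a distance at most $\ell_{j-1}$. So the two ends of each remaining path lie at distance at most $K\ell_{j-1}$ in $\Gamma$.

**Step 3: dense sets at both ends.** Put
$$A_{v,p}=\{x:(v,x,p)\in A\},\qquad B_{v,q}=\{y:(v,y,q)\in B\}.$$
At most $\delta n$ men of $A$ belong to sets $A_{v,p}$ of density less than $\delta$. The same holds for $B$. Discard the paths with such an endpoint. At least $\varepsilon n/2-2\delta n=\varepsilon n/4$ paths remain.

Let $V'$ be the set of vertices of $\Gamma$ at which they start. Each vertex carries $n/|V|$ core men, so $|V'|\ge\varepsilon|V|/4\ge\delta|V|$.

For each $u\in V'$, choose one remaining path starting at $u$. It provides

* a set $A^u=A_{u,p(u)}$ of density at least $\delta$;
* a set $B^u=B_{v(u),q(u)}$ of density at least $\delta$;
* a walk from $u$ to $v(u)$ of length at most $K\ell_{j-1}$, with permutation $\rho_u$.

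**Step 4: a blocking pair.** For $u\in V'$, define
$$\Lambda_u=J(A^u)\cup\rho_u^{-1}\big(J(B^u)\big).$$
Each list has size at most $2t$. By Lemma 8(c), some walk of length $3$ from $u\in V'$ to $u'\in V'$ has a permutation $\pi$ with $\pi(\Lambda_u)\cap\Lambda_{u'}=\emptyset$. In particular,
$$\rho_{u'}\pi\big(J(A^u)\big)\cap J(B^{u'})=\emptyset.$$

The permutation $\rho_{u'}\pi$ belongs to a walk from $u$ to $v(u')$ of length at most $3+K\ell_{j-1}=\ell_j$. By (4), we may apply Lemma 7 to $A^u$, $B^{u'}$ and this permutation, with $S=S_{p(u)}$ and $T=S_{q(u')}$.

We obtain $x\in A^u$ and $y\in B^{u'}$ for which the man $(u,x,p(u))\in A$ and the woman $(v(u'),y,q(u'))\in B$ form an $\ell_j$-admissible pair. This contradicts (7).

Hence $\mathrm{OPT}<(1+\varepsilon)n$. This proves Theorem 6, and with it Theorem 1. ∎
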